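\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Integral points on curves over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be an affine curve over $\Q$, of any genus, with at least five points at infinity.
We bound effectively the height of the integral points of $U$ over all imaginary quadratic fields at once.
The bound requires no information on the Mordell--Weil group.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field and $S$ a finite set of places of $K$ containing the infinite ones.
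Let $U\subset\mathbb{A}^m$ be a smooth, closed, geometrically irreducible curve defined over $K$.
We denote by $X$ its smooth projective model, by $g$ its genus, and by $\Sigma=X(\Kb)\setminus U(\Kb)$ its set of points at infinity.
This set has $q$ elements, which form $r$ orbits under $\Gal(\Kb/K)$.

For $P$ in $U(\Kb)$, let $\|P\|_v$ be the largest $v$-adic absolute value of a coordinate of $P$.
The absolute logarithmic height $h(P)$ is the usual weighted sum of the numbers $\log^+\|P\|_v$.
We write $h^S(P)$ for the part of this sum coming from the places not above $S$.
Thus $P$ is $S$-integral exactly when $h^S(P)=0$.
Degrees and conjugates are taken over $K$.

Siegel's theorem has the following extension to points whose field of definition varies.
Corvaja and Zannier \cite{CZ04} treated the case $d=2$ with the Subspace Theorem.
The general case follows from an inequality of Vojta \cite{Vo92}; see Levin \cite{Le16}, who obtained a complete criterion.

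\begin{theorem}\label{Fin}
If $q\ge 2d+1$, then $U$ has only finitely many $S$-integral points of degree at most $d$.
\end{theorem}

The assumption on $q$ cannot be weakened, even for imaginary quadratic points.
Indeed, the curve $x^2-2y^2=1$, $x^2+z^2=3$ has four points at infinity, and every large solution of the Pell equation gives an integral point on it over an imaginary quadratic field.

The proofs of Theorem \ref{Fin} give no bound for the height of the points.
For $d=1$, linear forms in logarithms provide one in genus one \cite{BaCo70}, and whenever an \'etale cover of $U$ carries two independent units \cite{Bi95}.
Levin \cite{Le14} extended this method to higher dimension, again under a hypothesis on units.
For a general curve there are no nonconstant units, and the results known to us use generators of the Mordell--Weil group.
The closest to our subject is due to Mello \cite[Corollary G]{Me26}, whose proof rests on linear forms in abelian logarithms.

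\begin{theorem}\label{Mello}
Assume that $X$ is not hyperelliptic, that $g\ge3$, and that $\Sigma$ consists of more than $|S|$ points rational over $K$.
Then the height of the $S$-integral points of degree at most $2$ is bounded effectively in terms of $U$, $K$, $S$ and a basis of $\mathrm{Jac}(X)(K)$ modulo torsion.
\end{theorem}

No algorithm is known to produce such a basis in general.
Our aim is to obtain bounds which need neither units nor a basis.
Let us first record what Runge's elementary method gives, in the form due to Bombieri \cite{Bo83} (see also \cite{Le08}).
For $v$ in $S$ and $\eps>0$, let $\nu_v(P,\eps)$ be the number of conjugates $P'$ of $P$ with
$$
\log\|P'\|_v\ge \eps\, h(P).
$$
This number does not depend on the extension of $v$ to $\Kb$.

\begin{lemma}\label{Runge}
Let $d$ be a positive integer.
One can compute positive numbers $\eps$, $\tau$, $h_0$ such that
$$
\sum_{v\in S}\nu_v(P,\eps)\ge r
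$$
for every $P$ in $U(\Kb)$ of degree at most $d$ with $h(P)>h_0$ and $h^S(P)\le\tau h(P)$.
\end{lemma}

This settles the case $r>d|S|$.
It gives no bound when the points at infinity are all conjugate, as they are for a general plane curve.
Our first result has no condition on $r$.

\begin{theorem}\label{Main}
Let $K=\Q$ and $S=\{\infty\}$.
Assume that $q\ge5$, or that $q\ge3$ and all the points at infinity are real.
One can compute positive numbers $\tau$ and $h_0$, depending only on $U$, such that every point $P$ of $U$ with coordinates in an imaginary quadratic field satisfies
$$
h(P)\le h_0\quad\hbox{or}\quad h^S(P)>\tau h(P).
$$
In particular, the integral points of $U$ over all imaginary quadratic fields can be effectively listed.
\end{theorem}

Theorem \ref{Main} applies to every equation $f(x,y)=0$, where $f$ in $\Z[x,y]$ is absolutely irreducible and its leading form has at least five distinct linear factors.
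Indeed, the coordinates on the normalization are integral over $\Q[x,y]$, so the nonsingular integral solutions lift to points with $h^S$ effectively bounded.
We derive the theorem from the following statement: an integral point of large height cannot have all its conjugates large at the same place.

\begin{theorem}\label{Gen}
Let $d$ be a positive integer with $q\ge2d+1$, and let $\eps>0$.
One can compute positive numbers $\tau$ and $h_0$, depending only on $U$, $K$, $S$, $d$ and $\eps$, with the following property.
If $P$ in $U(\Kb)$ has degree $d$, if $h(P)>h_0$, and if $\nu_v(P,\eps)=d$ for some $v$ in $S$, then $h^S(P)>\tau h(P)$.
\end{theorem}

Together with Lemma \ref{Runge}, this replaces $d$ by $d-1$ in Runge's condition.

\begin{theorem}\label{Orb}
If $q\ge2d+1$ and $r>(d-1)|S|$, then the $S$-integral points of $U$ of degree at most $d$ can be effectively listed.
\end{theorem}

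For $d=1$ the condition on $r$ is empty and we have Siegel's theorem for $q\ge3$ in effective form.
Our concern is with $d\ge2$.
For $d=2$ and $q\ge5$, Theorem \ref{Orb} removes from Theorem \ref{Mello} the Mordell--Weil basis and the assumptions on $X$.

The second alternative in Theorem \ref{Main} is of the same kind as Feldman's power saving in Liouville's inequality \cite{Fe71}.
On the projective line, results of this kind for the approximation by quadratic numbers are due to Bajpai and Bugeaud \cite{BaBu24}.
Totally real Thue inequalities over imaginary quadratic fields are treated in \cite{GJR18}.

Here is the idea of the proof.
Let $A$ and $A'$ be two points at infinity.
For every $b$ there is a function with a pole of order at most $b$ at $A$, a zero of order at least $b-g$ at $A'$, and no pole outside $\{A,A'\}$.
The norms of the values of these functions at $P$ behave like the powers of an $S$-unit, up to factors of height $O(h(P))$.
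Lemma \ref{Key} shows that such a sequence cannot be very close to a fixed space of small dimension.

Several ingredients are borrowed.
Expanding functions at the points at infinity goes back to Runge and is the starting point of \cite{CZ02}.
An auxiliary number close to $1$, found by the box principle, is used by Bombieri \cite{Bo93} and by Bombieri and Cohen \cite{BoCo97}.
We estimate a determinant in the manner of Laurent \cite{La94}, and we count the zeros of a discrete Wronskian as Guruswami and Kopparty \cite{GK16} do.

We do not make Theorem \ref{Fin} effective in full.
For $K=\Q$, $S=\{\infty\}$, $d=2$ and $q\ge5$, one case escapes us: the points at infinity are all conjugate, one of them is real, and $P$ is a real quadratic point with only one large conjugate.
On the projective line this is a norm form equation in three variables.
Also, our constants are computable, but we have not made them explicit.

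Mello \cite[Section 1]{Me26} reports that a recent preprint of OpenAI and an announcement of Alp\"oge claim an effective form of Vojta's conjecture for points of bounded degree.
If confirmed, this should give effective statements more general than ours.
The proofs below are unconditional and do not depend on these claims.

\section{Proofs}

Put $L=K(\Sigma)$ and $D=[L:\Q]$, and let $\cS$ be the set of places of $L$ above $S$.
For a place $v$ of $L$, the absolute value $|\cdot|_v$ extends the usual or the $p$-adic absolute value of $\Q$, and we fix an extension of it to $\Kb$.
The product formula holds with the weights $\omega_v=[L_v:\Q_v]/D$, which lie in $[1/D,1]$.
The weights of the infinite places have sum $1$.
All constants, including those implied by $O$, are effectively computable and independent of $P$.

Set $N=2g+1$.
For $A$ in $\Sigma$, choose a function $g_A$ in $L(X)$ whose only pole is $A$, of order $N$.
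We make this choice compatibly with the Galois action, so that $\sigma(g_A)=g_{\sigma A}$.
For $P$ in $U(\Kb)$, put
$$
\lambda_{A,v}(P)=\frac1N\log^+|g_A(P)|_v .
$$
These are Weil functions. We include a proof of the two standard properties that we need.

\begin{lemma}\label{Weil}
In each of the following statements, the numbers $\gamma_v\ge0$ are computable, independent of $P$, and zero for almost all $v$.

{\rm(a)} Let $f$ be nonzero in $L(X)$, and let $m_A$ be integers with $\dv f\ge-\sum_{A\in\Sigma}m_AA$.
Then $\log|f(P)|_v\le\sum_A m_A\lambda_{A,v}(P)+\gamma_v$.

{\rm(b)} If $A\ne A'$, then $\min\{\lambda_{A,v}(P),\lambda_{A',v}(P)\}\le\gamma_v$.
\end{lemma}

\begin{proof}
For $I\subset\Sigma$, let $X_I$ be the open subset of $X$ on which the functions $1/g_A$, for $A\in I$, and $g_A$, for $A\notin I$, are regular.
The map $(g_A)_A\colon X\to(\mathbb{P}^1)^q$ is finite.
Hence $X_I$ is affine, and each regular function $F$ on $X_I$ is integral over the $L$-algebra generated by these $q$ functions.

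Given $P$ and $v$, take $I=\{A:|g_A(P)|_v>1\}$.
The $q$ generators have absolute value at most $1$ at $P$.
An integral equation for $F$ therefore gives $\log|F(P)|_v\le\gamma_v$.

For (a), apply this to $F=f^N\prod_{A\in I}g_A^{-m_A}$.
For (b), we may assume that $A$ and $A'$ lie in $I$.
Then $1/g_A$ and $1/g_{A'}$ have no common zero, so $1=F/g_A+F'/g_{A'}$ with $F$ and $F'$ regular on $X_I$.
We apply the bound to $F$ and $F'$.
\end{proof}

We say that $P$ is \emph{close to $A$ at $v$} if $\lambda_{A,v}(P)$ exceeds all the constants $\gamma_v$ in (b).
At a given place, a point is close to at most one point of $\Sigma$.

Apply (a) to the coordinate functions, and note that each $g_A$ is a polynomial in them.
We get a constant $c_1$ and numbers $\gamma_v$ as above with
\begin{equation}\label{comp}
\log^+\|P\|_v\le c_1\sum_A\lambda_{A,v}(P)+\gamma_v,\qquad
\sum_A\lambda_{A,v}(P)\le c_1\log^+\|P\|_v+\gamma_v .
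\end{equation}

Now let $P$ have degree $d$ and conjugates $P_1,\dots,P_d$. Put
$$
\Lambda_{A,v}=\sum_{i=1}^d\lambda_{A,v}(P_i),\qquad
H_A=\sum_v\omega_v\Lambda_{A,v},\qquad H=\sum_AH_A,
$$
and let $H^S$ be the part of $H$ coming from the places outside $\cS$.
By \eqref{comp}, we have
$$
h(P)=O(H+1),\qquad H=O(h(P)+1),\qquad H^S=O(h^S(P)+1).
$$

Let $A\ne A'$ be in $\Sigma$, and let $b\ge0$ be an integer.
By the Riemann--Roch theorem, there is a nonzero $f_b$ in $L(X)$ with
$$
\dv f_b\ge-bA-(g-b)A'.
$$
The number $x_b=f_b(P_1)\cdots f_b(P_d)$ lies in $L$.
It is nonzero as soon as $h(P)$ exceeds the heights of the zeros of $f_b$ on $U$.
By Lemma \ref{Weil},
\begin{equation}\label{xb}
\log|x_b|_v\le b(\Lambda_{A,v}-\Lambda_{A',v})+g\Lambda_{A',v}+\gamma_{b,v},
\end{equation}
with $\gamma_{b,v}=0$ for almost all $v$.
For $b\ge1$, the product formula then gives $H_{A'}-H_A\le gH/b+O_b(1)$.

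Consequently, given $\delta$ with $0<\delta\le1/(4q)$, we can compute $\tau$ and $h_0$ such that the conditions $h(P)>h_0$ and $h^S(P)\le\tau h(P)$ imply
\begin{equation}\label{delta}
H^S\le\delta H\quad\hbox{and}\quad|H_A-H_{A'}|\le\delta H\quad\hbox{for all $A,A'$ in $\Sigma$.}
\end{equation}
Then $\sum_{v\in\cS}\omega_v\Lambda_{A,v}\ge H/q-2\delta H\ge H/(2q)$.
Thus, for every $A$ in $\Sigma$, there is a place $u$ in $\cS$ with
\begin{equation}\label{big}
\Lambda_{A,u}\ge\frac{H}{2q|\cS|}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{Runge}]
We may assume that $P$ has degree exactly $d$. Take $\delta=1/(4q)$.
For each $v$ in $S$, fix a place $w(v)$ of $L$ above $v$.

Let $\mathcal{O}$ be an orbit in $\Sigma$.
The Galois group permutes the numbers $g_A(P_i)$ with $A\in\mathcal{O}$ and $1\le i\le d$.
Hence $\sum_{A\in\mathcal{O}}\Lambda_{A,u}$ depends only on the place of $K$ below $u$.
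By \eqref{big}, there are $v$ in $S$, an index $i$, and $A$ in $\mathcal{O}$ with
$$
\lambda_{A,w(v)}(P_i)\ge \frac{H}{2dq^2|\cS|}.
$$
When $H$ is large, Lemma \ref{Weil} (b) shows that different orbits give different pairs $(v,i)$.
By \eqref{comp}, each of these $r$ pairs satisfies $\log\|P_i\|_{w(v)}\ge\eps h(P)$ for a computable $\eps>0$.
\end{proof}

The next lemma is the heart of the paper.
It is essential that the constant $c'$ does not depend on the dimension $k$.

\begin{lemma}\label{Key}
Let $w$ be in $\cS$, and let $c\ge1$. Put
$$
c_2=c+(c+1)|\cS|,\qquad c'=2+(c_2+2)/\omega_w .
$$
For every $k\ge1$, one can compute an integer $B_1$ with the following property.
Given vectors $a_0,\dots,a_{B_1}$ in $L^k$, one can compute $H_0$ such that, for $H\ge H_0$, the conditions
\begin{gather}
\sum_v\omega_ve_v=0,\qquad H/c\le\max_v|e_v|\le cH,\label{k1}\\
\sum_v\omega_v\max_{0\le b\le B_1}\max\{0,\log|x_b|_v-be_v\}\le cH,\label{k2}\\
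|x_b-a_b\cdot z|_w\le e^{-c'H}\qquad(0\le b\le B_1)\label{k3}
\end{gather}
have no solution in nonzero elements $x_0,\dots,x_{B_1}$ of $L$, real numbers $e_v$ vanishing outside $\cS\setminus\{w\}$, and a vector $z$ in $\Kb^k$ with $\max_i|z_i|_w\le1$.
\end{lemma}

\begin{proof}
Put $W=30k^2$ and $M=e^{2c'W}$. Then
\begin{equation}\label{W}
4k\log(eW)\le W\quad\hbox{and}\quad 4k+2\le W.
\end{equation}
Suppose that there is a solution.

\smallskip
\emph{An auxiliary unit.}
By the $S$-unit theorem, one can compute $C$ such that every real vector $(t_v)_{v\in\cS}$ with $\sum\omega_vt_v=0$ lies within $C$, for the supremum norm, of the vector $(\log|u|_v)_{v\in\cS}$ of some $\cS$-unit $u$.
Put $B_0=\lfloor c\rfloor+1$.
For $i\ge0$, let $u_i$ be such a unit for $t_v=iB_0e_v/H$.
Since $e_w=0$, all the $u_i$ lie in the compact subset $e^{-C}\le|y|_w\le e^C$ of $L_w$.

The box principle gives a computable integer $I$, depending only on $L$, $\cS$, $w$ and $M$, and indices $0\le i<i'\le I$ with two properties.
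First, the error vectors $(\log|u_i|_v-iB_0e_v/H)_v$ and $(\log|u_{i'}|_v-i'B_0e_v/H)_v$ differ by at most $1$.
Second, $|u_i-u_{i'}|_w\le e^{-C}/M$.
Set
$$
B_1=IB_0,\qquad B=(i'-i)B_0,\qquad\eta=u_{i'}/u_i,\qquad\theta=\eta^{-1}-1 .
$$
Then $B_0\le B\le B_1$ and
\begin{equation}\label{eta}
|\theta|_w\le1/M,\qquad\bigl|\log|\eta|_v-Be_v/H\bigr|\le1\quad(v\in\cS).
\end{equation}
By \eqref{k1}, we have $B\max_v|e_v|/H>1$. Hence $\eta\ne1$, that is, $\theta\ne0$.

From now on, $H$ is large in terms of $B_1$ and of the vectors $a_b$, on which the implied constants may depend.

\smallskip
\emph{A long sequence of small height.}
Put $n=\lfloor H/B\rfloor$ and $T=\lfloor H/W\rfloor$, so that $T\ge H/(2W)$.
We cut the integers $0\le j<Bn$ into $B$ blocks of length $n$, and we set
$$
b(j)=\lfloor j/n\rfloor,\qquad y_j=x_{b(j)}\,\eta^{-j}.
$$
We have $-1<b(j)-j/n\le0$ and $0\le j/n-jB/H\le B^2/H\le1$.
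By \eqref{eta}, it follows that
$$
\bigl|b(j)e_v-j\log|\eta|_v\bigr|\le|e_v|+H\le(c+1)H\qquad(v\in\cS).
$$
The left-hand side is zero for $v$ outside $\cS$.
Together with \eqref{k2}, this gives
\begin{equation}\label{hy}
\sum_v\omega_v\log^+\max_j|y_j|_v\le c_2H .
\end{equation}
For $0\le j<Bn$ and $0\le l<2T$, we also get from \eqref{W} that
\begin{equation}\label{binom}
\binom jl\le\Bigl(\frac{eH}{2T}\Bigr)^{2T}\le(eW)^{2H/W}\le e^{H/(2k)} .
\end{equation}

Write $a_b=(a_{b,1},\dots,a_{b,k})$.
Let $\cA$ be the subspace of $L^{Bn}$ spanned by the $2kT$ vectors
\begin{equation}\label{gen}
\Bigl(a_{b(j),i}\binom jl\Bigr)_{0\le j<Bn}\qquad(1\le i\le k,\ 0\le l<2T).
\end{equation}
We claim that the $T$ vectors
$$
Y_l=\Bigl(\binom jl\,y_j\Bigr)_{0\le j<Bn}\qquad(0\le l<T)
$$
are linearly dependent modulo $\cA$.

\smallskip
\emph{Proof of the claim.}
The function $\rho(j)=\sum_{l<T}\binom jl\theta^l$ is a polynomial in $j$ of degree less than $T$.
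Since $\eta^{-j}=(1+\theta)^j$, we have
$$
|\eta^{-j}|_w\le2^H\quad\hbox{and}\quad|\eta^{-j}-\rho(j)|_w\le2^HM^{-T}\le2^He^{-c'H}.
$$
By \eqref{k3}, we deduce that
$$
\bigl|y_j-(a_{b(j)}\cdot z)\,\rho(j)\bigr|_w=O\bigl(2^He^{-c'H}\bigr).
$$
For $l<T$, the polynomial $\binom jl\rho(j)$ has degree less than $2T$.
In view of \eqref{binom}, each $Y_l$ is thus the sum of an element of $\cA\otimes\Kb$ and of a vector whose entries have $w$-adic absolute value at most $e^{-(c'-2)H}$.

Assume that the claim is false.
Choose a basis of $\cA$ among the vectors \eqref{gen}, and append $Y_0,\dots,Y_{T-1}$ to it.
The matrix with these rows has a nonzero maximal minor $\Delta$ in $L$, of order at most $(2k+1)T$.
We bound $\sum_v\omega_v\log|\Delta|_v$ by expanding the determinant.
At the place $w$, we first use row operations to replace each $Y_l$ by the small vector found above.
The contributions are as follows.
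\begin{itemize}
\item The number of terms and the entries of the $a_b$ contribute $O(T\log H)$.
\item By \eqref{binom}, the binomial coefficients contribute at most $TH$ in the rows from $\cA$, and at most $TH/2$ in the rows $Y_l$.
\item By \eqref{hy}, the numbers $y_j$ contribute at most $c_2TH$ at the places other than $w$.
\item The $T$ small rows at $w$ contribute at most $-\omega_w(c'-2)TH$, which equals $-(c_2+2)TH$.
\end{itemize}
The total is at most $-TH/2+O(T\log H)$.
For large $H$ this contradicts the product formula, and the claim follows.

\smallskip
\emph{Counting zeros.}
By the claim, there are a nonzero polynomial $R$ of degree less than $T$ and polynomials $R_1,\dots,R_k$ of degree less than $2T$, all over $L$, with
\begin{equation}\label{rel}
x_{b(j)}\,R(j)\,\eta^{-j}=\sum_{i=1}^ka_{b(j),i}\,R_i(j)\qquad(0\le j<Bn).
\end{equation}
Let $\varphi_1,\dots,\varphi_p$, where $0\le p\le k$, be a basis of the span of the $R_i$ made of monic polynomials of distinct degrees $\mu_1,\dots,\mu_p$.
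Put $\varphi_0(j)=R(j)\eta^{-j}$.
With $\nabla\varphi(j)=\varphi(j+1)-\varphi(j)$, write
$$
\det\bigl(\nabla^l\varphi_i(j)\bigr)_{0\le l,i\le p}=\eta^{-j}F(j).
$$
Then $F$ is a polynomial of degree less than $(2k+1)T$.

Let us check that $F$ is not zero.
The polynomial $\eta^j\nabla^l\varphi_0(j)$ has the same degree as $R$, because its leading coefficient is that of $R$ multiplied by $\theta^l$.
Expand the determinant along the column $i=0$.
The cofactor of row $l$ has degree at most
$$
\mu_1+\dots+\mu_p-\frac{p(p+1)}2+l .
$$
For $l=p$, the coefficient in this degree is, up to sign,
$$
\det\bigl(\mu_i(\mu_i-1)\cdots(\mu_i-l'+1)\bigr)_{0\le l'<p,\ 1\le i\le p}=\prod_{i<i'}(\mu_{i'}-\mu_i)\ne0 .
$$
So the term $l=p$ has larger degree than all the others, and $F\ne0$.

No $x_b$ vanishes.
Hence \eqref{rel} shows that, on each block, $\varphi_0$ coincides with a linear combination of $\varphi_1,\dots,\varphi_p$.
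Therefore $F(j)=0$ whenever $j,j+1,\dots,j+p$ lie in the same block.
This gives at least $B(n-k)$ zeros of $F$, and by \eqref{W} we obtain
$$
H-B(k+1)\le B(n-k)<(2k+1)T\le H/2 .
$$
This is impossible for $H\ge2B_1(k+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gen}]
Suppose that $P$ has degree $d$, that $\nu_v(P,\eps)=d$ for some $v$ in $S$, and that $h^S(P)\le\tau h(P)$.
We show that $H$ is effectively bounded if $\tau$ is small enough.
We may assume \eqref{delta}, with a number
$$
\delta\le\frac1{16qD|\cS|}
$$
to be fixed below.

Let $w$ be a place of $L$ above $v$.
By \eqref{comp}, there is a computable $\eps_1>0$, independent of $\delta$, such that for large $H$ we can find $Q_1,\dots,Q_d$ in $\Sigma$ with
\begin{equation}\label{near}
\lambda_{Q_i,w}(P_i)\ge\eps_1H\qquad(1\le i\le d).
\end{equation}

\smallskip
\emph{Choice of two points at infinity.}
Take $A$ in $\Sigma\setminus\{Q_1,\dots,Q_d\}$, and a place $u$ in $\cS$ satisfying \eqref{big}.
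At $u$, one of the $P_i$ is close to $A$.
Hence at most $d-1$ other points of $\Sigma$ have some $P_i$ close to them at $u$.
Since $q\ge2d+1$, the set $\Sigma\setminus\{A,Q_1,\dots,Q_d\}$ has at least $d$ elements.
So it contains a point $A'$ with
\begin{equation}\label{Aprime}
\Lambda_{A',u}=O(1).
\end{equation}
There are only finitely many possibilities for $w,u,Q_1,\dots,Q_d,A,A'$, and we treat each one separately.
Let $f_b$ and $x_b$ be attached to $A$ and $A'$ as in \eqref{xb}.

\smallskip
\emph{The numbers $e_v$.}
For $v$ in $\cS$, put $e'_v=\Lambda_{A,v}-\Lambda_{A',v}$. Then $|e'_v|\le DH$.
By \eqref{near} and Lemma \ref{Weil} (b), we have $e'_w=O(1)$.
By \eqref{big} and \eqref{Aprime}, we have $e'_u\ge H/(2q|\cS|)-O(1)$, and in particular $u\ne w$.
Finally, \eqref{delta} gives
$$
\Bigl|\sum_{v\in\cS}\omega_ve'_v\Bigr|\le2\delta H .
$$
Set $e_v=0$ for $v=w$ and for $v\notin\cS$.
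Set $e_v=e'_v$ for $v\in\cS\setminus\{u,w\}$, and define $e_u$ by the condition $\sum\omega_ve_v=0$.
Then
\begin{equation}\label{corr}
\sum_{v\in\cS}\omega_v|e_v-e'_v|\le2\delta H+O(1).
\end{equation}
For large $H$, it follows that $e_u\ge H/(4q|\cS|)$ and that $|e_v|\le2DH$ for all $v$.
Thus \eqref{k1} holds with
$$
c=4q|\cS|+2D+g+1 .
$$

We now fix the remaining parameters, in this order.
Let $c'$ be the number attached to $c$ and $w$ in Lemma \ref{Key}.
Put $\kappa=\lceil(c'+1)/\eps_1\rceil$ and $k=\kappa^d$.
Let $B_1$ be the integer attached to $k$ in that lemma.
Finally, take $\delta\le1/(4B_1)$; this determines $\tau$.

For large $H$, the numbers $x_0,\dots,x_{B_1}$ are nonzero.
By \eqref{xb}, \eqref{delta} and \eqref{corr}, the left-hand side of \eqref{k2} is at most
$$
gH_{A'}+B_1\sum_{v\in\cS}\omega_v|e_v-e'_v|+B_1H^S+O(1)\le gH+3B_1\delta H+O(1).
$$
For large $H$ this is at most $(g+1)H$. So \eqref{k2} holds.

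\smallskip
\emph{Expansion at the points $Q_i$.}
Let $t_i$ in $L(X)$ have a simple zero at $Q_i$ and no pole other than $A$.
The function $f_b$ is regular at $Q_i$, so we can write
$$
f_b=\sum_{l<\kappa}\alpha_{b,i,l}\,t_i^l+r_{b,i}.
$$
Here the $\alpha_{b,i,l}$ lie in $L$, and $r_{b,i}$ vanishes to order at least $\kappa$ at $Q_i$ and has no pole outside $\{A,A'\}$.
By Lemma \ref{Weil} and \eqref{near},
$$
|t_i(P_i)|_w=O(e^{-\eps_1H})\quad\hbox{and}\quad|r_{b,i}(P_i)|_w=O(e^{-\kappa\eps_1H}).
$$
Index the coordinates of $L^k$ by the tuples $(l_1,\dots,l_d)$ with $0\le l_i<\kappa$, and put
$$
a_b=\Bigl(\prod_{i=1}^d\alpha_{b,i,l_i}\Bigr)_{l_1,\dots,l_d},\qquad
z=\Bigl(\prod_{i=1}^dt_i(P_i)^{l_i}\Bigr)_{l_1,\dots,l_d}.
$$
The vectors $a_b$ are computable and independent of $P$.
For large $H$, the entries of $z$ have $w$-adic absolute value at most $1$.
Multiplying the $d$ expansions, we get
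$$
|x_b-a_b\cdot z|_w=O(e^{-\kappa\eps_1H})=O(e^{-(c'+1)H}).
$$
Thus \eqref{k3} also holds for large $H$.
Lemma \ref{Key} now bounds $H$, and hence $h(P)$, effectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $P$ have coordinates in an imaginary quadratic field, and let $d\le2$ be its degree.
Its conjugates have the same archimedean norm $\|P\|$, and $h(P)=\log^+\|P\|+h^S(P)$.
If $h(P)>0$ and $h^S(P)\le h(P)/2$, we therefore have $\nu_\infty(P,1/2)=d$.
When $q\ge2d+1$, we conclude by Theorem \ref{Gen}.

There remains the case where $d=2$, $q\ge3$ and all the points of $\Sigma$ are real.
In the proof of Theorem \ref{Gen}, the assumption $q\ge2d+1$ served only to find $A$ and $A'$.
Here $L$ is totally real, and $P_1$, $P_2$ are complex conjugate at every infinite place.
Hence $\lambda_{A,v}(P_1)=\lambda_{A,v}(P_2)$ for all $A$ in $\Sigma$ and all $v$ in $\cS$.
We can thus take $Q_1=Q_2$ in \eqref{near}.

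Let $A$ and $A'$ be any two other points of $\Sigma$.
At a place $u$ satisfying \eqref{big}, both $P_1$ and $P_2$ are close to $A$, so \eqref{Aprime} holds.
The rest of the proof is unchanged.
The last assertion of the theorem follows because the points of bounded height and degree can be listed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Orb}]
Let $\eps$ be given by Lemma \ref{Runge}, and let $P$ be an $S$-integral point of degree $d'\le d$ and of large height.
Since $r>(d'-1)|S|$, the lemma gives a place $v$ in $S$ with $\nu_v(P,\eps)=d'$.
As $q\ge2d'+1$ and $h^S(P)=0$, Theorem \ref{Gen} bounds $h(P)$ effectively.
\end{proof}

\end{document}
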